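\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\begin{trivlist}\item[]{\it #1.}}{\hfill$\square$\end{trivlist}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\ddc}{dd^c}
\newcommand{\E}{\mathcal{E}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\supp}{\mathrm{supp}}

\title{Green currents of polynomial and rational maps\\ in every bidegree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a dominant rational self-map of a projective manifold, with dynamical degrees $\lambda_p$. Suppose that $\lambda_p/\lambda_{p-1}>\max(1,\lambda_{p+1}/\lambda_p)$. If $f$ has algebraic coefficients, we prove that $\lambda_p^{-n}(f^n)^*\omega^p$ converges exponentially fast to a nonzero invariant current with no mass on pluripolar sets. No regularity or algebraic stability is assumed. In a family defined over $\Qbar$, the same holds outside a pluripolar set of parameters. For polynomial maps these currents are successive generalized intersections, and they are carried by sets of decreasing escape rate. The exceptional parameters cannot be removed. We construct a rational map of $\P^3$ and a polynomial map of $\C^4$ for which the sequence, and even its Ces\`aro means, diverge in the bidegree of the dominant dynamical degree.
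\end{abstract}

\section{Introduction}

Let $f$ be a dominant polynomial map of $\C^k$. The escape rate of a point $z$ is
$$\alpha(z):=\limsup_{n\to\infty}\big(\log^+|f^n(z)|\big)^{1/n}.$$
For the semi-regular maps of Dinh and Sibony \cite{DS1}, the largest values $d_1>d_2>\cdots$ of $\alpha$ define a filtration of $\C^k$. Each step carries a Green function $G_i=\lim d_i^{-n}\log^+|f^n|$, and the successive products of the $\ddc G_i$ are invariant currents of increasing bidegree. Semi-regularity is a condition on the leading terms of $f$. Without it the values of $\alpha$ may fill an interval \cite{DDS}, and the construction breaks down. We ask whether the currents exist nevertheless.

The question makes sense for a dominant rational self-map $f$ of a projective manifold $X\subset\P^N$ of dimension $k$. Let $\omega$ be the restriction of the Fubini--Study form and put $\omega_n:=(f^n)^*\omega$. Products of such forms are taken on a Zariski open set where they are smooth, and extended by zero. The dynamical degrees are
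$$\lambda_p:=\lim_{n\to\infty}\delta_p(n)^{1/n},\qquad
\delta_p(n):=\int_X\omega_n^p\wedge\omega^{k-p},$$
see \cite{RS,DS2}. We set $\lambda_{k+1}:=0$. The {\it multipliers} $\alpha_p:=\lambda_p/\lambda_{p-1}$ form a non-increasing sequence. We call $p\in\{1,\ldots,k\}$ a {\it break} if
$$\rho_p:=\Big(\frac{\max(1,\alpha_{p+1})}{\alpha_p}\Big)^{1/2}<1.$$
Thus there is one break for each distinct multiplier larger than $1$. If one dynamical degree is larger than all the others, its index is a break. At an index which is not a break, elementary examples show that the normalized forms $\omega_n^p$ need not converge (Section 5). The problem of convergence at the breaks goes back to the work of Russakovskii--Shiffman \cite{RS} and Sibony \cite{Si}. It turns out that the answer depends on the arithmetic of the coefficients.

Suppose first that $f$ is defined over $\Qbar$. We prove that at every break
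$$\lambda_p^{-n}(f^n)^*\omega^p\longrightarrow c_pT_p,\qquad f^*T_p=\lambda_pT_p,$$
where $c_p>0$ and $T_p$ is a positive closed current of mass $1$ with no mass on pluripolar sets (Theorem \ref{main}). The error is $O(\rho^n)$ for every $\rho>\rho_p$. In any family defined over $\Qbar$, however degenerate its members are, the conclusion holds outside a pluripolar set of complex parameters.

When $f$ is polynomial, this recovers much of the semi-regular picture. Let $p_1<\cdots<p_s$ be the breaks and $d_1>\cdots>d_s$ the corresponding multipliers, and put $d_{s+1}:=1$. Up to a positive constant,
$$T_{p_i}=\lim_{n\to\infty}\Big(d_i^{-n}\ddc\log\sqrt{1+|f^n|^2}\Big)^{p_i-p_{i-1}}\wedge T_{p_{i-1}},$$
and $T_{p_i}$ is carried by $\{\alpha\le d_{i+1}\}$ (Theorem \ref{poly}). If all multipliers exceed $1$, the last current is the equilibrium measure.

For arbitrary complex coefficients, convergence fails. Consider
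$$f(x,y,w)=\Big(y,\ \beta x\Big(\frac{y-a}{y-1}\Big)^2,\ xw^2\Big).$$
For $(a,\beta)$ in a residual subset of the torus $|a|=|\beta|=1$, the multipliers are $1+\sqrt2$, $2$ and $\sqrt2-1$, so $2$ is a break. Yet no normalization of $(f^n)^*\omega^2$ converges to a nonzero current on $\P^3$ (Theorem \ref{div}). This gives examples in all bidegrees $2\le p\le k-1$, and polynomial examples from dimension $4$ on.

The convergence comes from one inequality. We pass from $\omega_n^p$ to $\omega_{n+1}^p$ one factor at a time. Each difference is the curvature of a Hermitian line bundle of degree zero, and a test function is a metric on the trivial bundle. The arithmetic Hodge index theorem is a Cauchy--Schwarz inequality for two such objects. The square of the first grows at most like $\max(\lambda_p,\lambda_{p+1})^n$ and that of the second like $\lambda_{p-1}^n$. Their geometric mean is exponentially smaller than $\lambda_p^n$ exactly when $p$ is a break.

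Section 2 treats rational maps and Section 3 polynomial maps. Section 4 contains the counterexamples and Section 5 some consequences and remaining questions. The arithmetic intersection theory that we need is collected in an appendix.

Green currents were constructed for $p=1$ and algebraically stable maps in \cite{Si}, and for $p=k$ in \cite{RS,Gu}. On surfaces, polynomial maps are treated in \cite{FJ} and toric maps without a stable model in \cite{DR}. In intermediate bidegrees, the constructions known to us need hypotheses on the indeterminacy sets \cite{Si,GS,DS1,DS3,DTV}. The numerical statement $\delta_p(n)\sim c\lambda_p^n$ is due to Dang--Favre \cite{DaF} for $p=1$ and to Hu \cite{Hu} in general. The use of mixed degrees along an orbit comes from Xie \cite{Xi} and \cite{Hu}. The growth rate of their arithmetic analogues was found by Song \cite{So}, and Hu--Song \cite{HS} use the arithmetic Hodge index theorem to bound heights of orbits. Jonsson and Reschke \cite{JR} showed that algebraic coefficients give energy estimates for birational surface maps. The idea of driving an orbit very close to an indeterminacy point by a Liouville rotation is due to Favre \cite{Fa} and Buff \cite{Bu}. Our example makes two such rotations compete.

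\section{Rational maps}

Let $X\subset\P^N$ and $B$ be connected projective manifolds defined over $\Qbar$. A {\it family} is a dominant rational self-map $(t,x)\mapsto(t,f_t(x))$ of $B\times X$ defined over $\Qbar$. For a list $I=(n_1,\ldots,n_r)$ of $r\le k$ non-negative integers, put
$$\omega_I:=\omega_{n_1}\wedge\cdots\wedge\omega_{n_r},\qquad
\delta_I:=\int_X\omega_I\wedge\omega^{k-r},\qquad S_I:=\omega_I/\delta_I.$$
These are computed for $f=f_t$. Each $S_I$ is a positive closed current of mass $1$. Outside a countable union of proper subvarieties of $B$, all the $\delta_I$ are independent of $t$. In Sections 2, 3 and 6, degrees and breaks refer to these generic values. A property holds for {\it quasi-every} $t$ if it holds outside a pluripolar subset of $B$. If $B$ is a point, that subset is empty and we are dealing with a single map defined over $\Qbar$.

Let $U$ be the Zariski open set where $f$ is holomorphic and locally invertible. If a positive current $T$ has no mass on proper subvarieties, $f^*T$ denotes its pull-back to $U$, extended by zero.

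\begin{theorem}\label{main}
Let $p$ be a break of the family. For quasi-every $t$, the map $f=f_t$ has a positive closed $(p,p)$-current $T_p$ of mass $1$ with the following properties.
\begin{enumerate}
\item There is $c_p>0$, and for each $\rho>\rho_p$ a constant $C$, such that
$$\big|\langle\lambda_p^{-n}(f^n)^*\omega^p-c_pT_p,\Phi\rangle\big|\le C\rho^n\|\Phi\|_{\mathcal C^1}$$
for all $n$ and all smooth $(k-p,k-p)$-forms $\Phi$.
\item $T_p$ has no mass on pluripolar sets.
\item $f^*T_p=\lambda_pT_p$.
\end{enumerate}
\end{theorem}

We first explain how exceptional parameters are measured. Let $\omega_B$ be a Fubini--Study form on $B$ and $b:=\dim B$. For a bounded $\omega_B$-psh function $\psi$, let $\nu_\psi$ be the probability measure proportional to $(\omega_B+\ddc\psi)^b$. For a Borel function $\xi:B\to[0,\infty]$, put
$$\|\xi\|:=\sup_{0\le\psi\le1}\int_B\xi\,d\nu_\psi.$$
This quantity is countably subadditive and satisfies Fatou's lemma. If $\|\xi\|$ is finite, then $\xi$ is finite quasi-everywhere, because a Borel set of zero capacity is pluripolar \cite{BT,GZ}. If $\xi$ is lower semicontinuous, $\|\xi\|$ is at most the supremum of $\int\xi\,d\nu_\psi$ over {\it smooth} $\psi$ with $0\le\psi\le2$. This follows from decreasing regularization and the continuity theorem of \cite{BT}.

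Next we fix test forms. At a given point, the K\"ahler forms cohomologous to $\omega$ span all real $(1,1)$-forms. So there is a finite set $\mathcal W$, containing $\omega^{k-p}$, of products $\Omega=\eta_1\wedge\cdots\wedge\eta_{k-p}$ of such K\"ahler forms, which spans the real $(k-p,k-p)$-forms at every point. By a partition of unity, each real test form can be written
\begin{equation}\label{test}
\Phi=\sum_{\Omega\in\mathcal W}\varphi_\Omega\,\Omega
\quad\mbox{with}\quad\|\varphi_\Omega\|_{\mathcal C^1}\le C\|\Phi\|_{\mathcal C^1}.
\end{equation}

Let $J$ be a list of length $p-1$ and let $m\ge0$. Write $I=(J,m)$ and $I'=(J,m+1)$. Define $\E_{J,m}(t)\in[0,\infty]$ as the best constant in
\begin{equation}\label{energy}
\big|\langle S_I-S_{I'},\varphi\,\Omega\rangle\big|^2\le
\E_{J,m}(t)\int_Xd\varphi\wedge d^c\varphi\wedge S_J\wedge\Omega,
\end{equation}
for smooth real functions $\varphi$ and $\Omega\in\mathcal W$. More precisely, take a smooth model $\Gamma$ of $B\times X$ on which the iterates involved are morphisms. We use this definition on a dense Zariski open subset of $B$ over which $\Gamma$ is a smooth family of such models of $X$, and put $\E_{J,m}:=0$ elsewhere.

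The next lemma uses the notation of the appendix. There $H_n$ is a nef Hermitian line bundle with curvature $\omega_n$, and $[\varphi]$ is the trivial bundle with metric $e^{-\varphi}$. Also $F=[1]$, and $\h_\psi\le\h$ are arithmetic intersection numbers of $k+1$ nef bundles. We write $H_J$ for the product of the $H_n$, $n\in J$.

\begin{lemma}\label{key}
There is $C>0$, independent of $J$ and $m$, such that
$$\|\E_{J,m}\|\le C\,\frac{\delta_J\ \h(H_JH_m^2H_0^{k-p})}{\delta_I^2}.$$
\end{lemma}

\begin{proof}
It is enough to treat one $\Omega$. Put
$$\ell_t(\varphi):=\langle S_I-S_{I'},\varphi\,\Omega\rangle,\qquad
e_t(\varphi):=\int_Xd\varphi\wedge d^c\varphi\wedge S_J\wedge\Omega.$$
The best constant in (\ref{energy}) is $\sup_\varphi\big(2\ell_t(\varphi)-e_t(\varphi)\big)$. For fixed $\varphi$, both terms are bounded and continuous in $t$ on our Zariski open set. Hence $\E_{J,m}$ is lower semicontinuous, and we may fix a smooth $\psi$ with $0\le\psi\le2$.

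Write $\eta_i=\omega+\ddc v_i$ with $v_i\ge0$. The bundles $H_0+[v_i]$ are nef. Consider the symmetric form
$$Q(x,y):=\h_\psi\Big(x\,y\,H_J\prod_{i=1}^{k-p}\big(H_0+[v_i]\big)\Big)$$
and the class $M:=H_m/\delta_I-H_{m+1}/\delta_{I'}$. Let $\varphi$ be a smooth real function on $B\times X$, and let $\varphi_t:=\varphi(t,\cdot)$. Formula (\ref{vertical}) and Stokes' theorem give
$$Q(F,F)=Q(M,F)=Q([\varphi],F)=0,\qquad Q(H_m,F)=\delta_I>0,$$
$$Q(M,[\varphi])=\int_B\ell_t(\varphi_t)\,d\nu_\psi,\qquad
Q([\varphi],[\varphi])=-\delta_J\int_Be_t(\varphi_t)\,d\nu_\psi.$$
By Proposition \ref{hodge}, $Q$ is negative semi-definite on $F^\perp$. Apply this to $M+[\varphi]/\delta_J$. Since nef bundles have non-negative squares, we obtain
\begin{equation}\label{CS}
\int_B\big(2\ell_t(\varphi_t)-e_t(\varphi_t)\big)\,d\nu_\psi
\le-\delta_JQ(M,M)\le\frac{2\delta_J\,Q(H_m,H_{m+1})}{\delta_I\delta_{I'}}.
\end{equation}

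Take $\varphi(t,x)=\sum_{i\le l}\chi_i(t)\varphi_i(x)$. No derivative of $\chi_i$ occurs in (\ref{CS}). By dominated convergence, the inequality remains true when the $\chi_i$ are the indicator functions of a Borel partition of $B$. So the left side may be replaced by the integral of $\max_{i\le l}\big(2\ell_t(\varphi_i)-e_t(\varphi_i)\big)$. Let $(\varphi_i)$ be a $\mathcal C^1$-dense sequence with $\varphi_1=0$, and let $l\to\infty$. We find that $\int\E_{J,m}\,d\nu_\psi$ is bounded by the right side of (\ref{CS}).

Finally, the $v_i$ are bounded and $H_0-F$ is nef. Hence $Q(H_m,H_{m+1})$ is at most $C\,\h(H_JH_mH_{m+1}H_0^{k-p})$. By Proposition \ref{growth}(1), replacing $m+1$ by $m$ in this expression and in $\delta_{I'}$ costs a bounded factor.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Put $S_n:=\omega_n^p/\delta_p(n)$. We pass from the list $(n,\ldots,n)$ to $(n+1,\ldots,n+1)$ in $p$ steps, raising one entry at a time. Let $\E_n$ be the sum of the $p$ corresponding constants $\E_{J,n}$. By Lemma \ref{key} and Proposition \ref{growth}(1) and (3),
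$$\|\E_n\|\le C\,\frac{\delta_{p-1}(n)\,\hat\delta_{p+1}(n)}{\delta_p(n)^2},
\qquad
\limsup_{n\to\infty}\|\E_n\|^{1/n}\le\frac{\lambda_{p-1}\max(\lambda_p,\lambda_{p+1})}{\lambda_p^2}=\rho_p^2.$$
So for quasi-every $t$ the series $\sum\rho^{-2n}\E_n(t)$ converges for all rational $\rho>\rho_p$. Fix such a $t$, lying in all the Zariski open sets used above, and fix $\rho_p<\rho<1$.

The integral in (\ref{energy}) is at most $C\|\varphi\|_{\mathcal C^1}^2$. By (\ref{test}), the currents $S_n$ therefore converge to a positive closed current $T_p$ of mass $1$, and
\begin{equation}\label{speed}
|\langle S_n-T_p,\Phi\rangle|\le C\rho^n\|\Phi\|_{\mathcal C^1}.
\end{equation}

We prove the second assertion. Let $\sigma:=T_p\wedge\omega^{k-p}$. If $\varphi$ is smooth and $\omega$-psh with $-R\le\varphi\le0$, then
$$\int d\varphi\wedge d^c\varphi\wedge S_J\wedge\omega^{k-p}
\le\int(-\varphi)(\omega+\ddc\varphi)\wedge S_J\wedge\omega^{k-p}\le R.$$
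Taking square roots in (\ref{energy}) and summing over all steps gives
$$\int|\varphi|\,d\sigma\le\int|\varphi|\,S_0\wedge\omega^{k-p}+C\sqrt R.$$
By decreasing regularization this applies to $\varphi=\max(v,-R)$, for any $\omega$-psh function $v\le-1$ and any $R\ge1$. Hence $R\,\sigma\{v\le-R\}\le C\|v\|_{L^1}+C\sqrt R$, and $\sigma\{v=-\infty\}=0$. Every pluripolar set is contained in a set of this form \cite{GZ}.

If $\Phi$ has compact support in $U$, then $f_*\Phi$ is smooth and
\begin{equation}\label{shift}
\delta_p(n+1)\,\langle S_{n+1},\Phi\rangle=\delta_p(n)\,\langle S_n,f_*\Phi\rangle.
\end{equation}
By the second assertion we can choose such a $\Phi$ with $\langle T_p,\Phi\rangle\ne0$. Then (\ref{speed}) shows that $\delta_p(n+1)/\delta_p(n)$ converges, with error $O(\rho^n)$. Its limit must be $\lambda_p$. Therefore $\delta_p(n)=c_p\lambda_p^n(1+O(\rho^n))$ with $c_p>0$, which gives the first assertion. Letting $n\to\infty$ in (\ref{shift}) for all $\Phi$ supported in $U$ gives the third.
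\end{proof}

\section{Polynomial maps}

Suppose now that $X=\P^k$ and that the $f_t$ are polynomial maps of $\C^k$. They need not be proper. Let $p_1<\cdots<p_s$ be the breaks and $d_i:=\alpha_{p_i}$. Set $p_0:=0$, $T_0:=1$ and $d_{s+1}:=1$. Then
$$\lambda_{p_i}=d_1^{p_1-p_0}\cdots d_i^{p_i-p_{i-1}}.$$
Put $u_n:=\log\sqrt{1+|f^n|^2}$, so that $\omega_n=\ddc u_n$ on $\C^k$, and $G_{i,n}:=d_i^{-n}u_n$.

\begin{theorem}\label{poly}
For quasi-every $t$ and every $1\le i\le s$, the current $T_{p_i}$ has all its mass in $\C^k$, and the following hold.
\begin{enumerate}
\item There is $\kappa_i>0$ such that, on $\C^k$,
$$\lim_{n\to\infty}(\ddc G_{i,n})^{p_i-p_{i-1}}\wedge T_{p_{i-1}}=\kappa_iT_{p_i}.$$
\item We have $\alpha(z)\le d_{i+1}$ for almost every $z$ with respect to the trace measure of $T_{p_i}$.
\item There is a closed ball $L\subset\C^k$ such that the maximum of $G_{i,n}$ on $L\cap\supp\,T_{p_{i-1}}$ has a positive lower limit as $n\to\infty$.
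\end{enumerate}
\end{theorem}

The first two assertions replace Theorem 3.5 of \cite{DS1}. The third says that the rate $d_i$ is really seen on the support of $T_{p_{i-1}}$.

\begin{proof}
The hyperplane at infinity is pluripolar, so it carries no mass. Write $p:=p_i$ and $q:=p_{i-1}$.

1. If $q=0$, this is Theorem \ref{main}. Suppose $q\ge1$. For $m\ge n$, let $I(m,n)$ be the list with $q$ entries equal to $m$ and $p-q$ entries equal to $n$. We pass from $I(m,n)$ to $I(m+1,n)$ in $q$ steps. Let $\E^{m,n}$ be the sum of the corresponding constants in (\ref{energy}). Lemma \ref{key} and Proposition \ref{growth} give
$$\|\E^{m,n}\|\le C\,
\frac{\delta_{q-1}(m-n)\,\delta_{p-1}(n)\cdot\hat\delta_{q+1}(m-n)\,\hat\delta_{p+1}(n)}
{\big(\delta_q(m-n)\,\delta_p(m)/\delta_p(m-n)\big)^2}
\le C_\epsilon e^{\epsilon m}\rho_q^{2(m-n)}\rho_p^{2n}$$
for every $\epsilon>0$. Choose $\rho$ with $\max(\rho_q,\rho_p)<\rho<1$. The sum of $\rho^{-2m}\|\E^{m,n}\|$ over all $n\le m$ is finite. So for quasi-every $t$ we have $\E^{m,n}(t)\le C\rho^{2m}$.

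It follows that $S_{I(m,n)}$ has a limit $R_n$ as $m\to\infty$. Since $S_{I(n,n)}=S_n$, estimate (\ref{speed}) gives
\begin{equation}\label{Rn}
|\langle R_n-T_p,\Phi\rangle|\le C\rho^n\|\Phi\|_{\mathcal C^1}.
\end{equation}
On $\C^k$, the current $S_{I(m,n)}$ is a multiple of $\omega_n^{p-q}\wedge\omega_m^q/\delta_q(m)$. The latter converges to $Z_n:=\omega_n^{p-q}\wedge T_q$. This limit is nonzero, because $\omega_n$ is strictly positive on a Zariski open set. Hence $R_n=\tau_nZ_n$ on $\C^k$ for a number $\tau_n$, which is positive for large $n$ by (\ref{Rn}).

Choose $\Phi$ with compact support in $U\cap\C^k$ and $\langle T_p,\Phi\rangle\ne0$. By invariance,
$$\langle Z_n,f_*\Phi\rangle=\lambda_q\langle Z_{n+1},\Phi\rangle,\qquad
\langle T_p,f_*\Phi\rangle=\lambda_p\langle T_p,\Phi\rangle.$$
With (\ref{Rn}), this yields $\tau_{n+1}/\tau_n=\lambda_q/\lambda_p+O(\rho^n)$. Since $\lambda_p/\lambda_q=d_i^{p-q}$, the sequence $\tau_nd_i^{n(p-q)}$ has a finite positive limit. The assertion follows.

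2. For $n\ge j$, put $\xi_{j,n}(t):=\int u_j\,S_n\wedge\omega^{k-p}$. As in Section 2, we use this definition on a Zariski open subset of $B$ and extend it by zero, which gives a lower semicontinuous function. By (\ref{height}) and Proposition \ref{growth}(2),
$$\|\xi_{j,n}\|\le\frac{\h(H_n^pH_jH_0^{k-p})}{\delta_p(n)}
\le C\,\frac{\hat\delta_p(n-j)\,\hat\delta_{p+1}(j)}{\delta_p(n)}.$$
Theorem \ref{main} gives $\delta_p(n)\sim c_p\lambda_p^n$. So Proposition \ref{growth}(3) gives $\hat\delta_p(n)\le C\lambda_p^n$. Consequently, uniformly in $n$,
$$\|\xi_{j,n}\|\le C\lambda_p^{-j}\hat\delta_{p+1}(j)\le C_\epsilon(d_{i+1}+\epsilon)^j.$$
By Fatou's lemma, $\xi_j:=\liminf_n\xi_{j,n}$ satisfies the same bound. If $\sigma$ is the trace measure of $T_p$, then $\int u_j\,d\sigma\le\xi_j(t)$. Hence, for quasi-every $t$ and all rational $\epsilon>0$, the function $\sum_j(d_{i+1}+2\epsilon)^{-j}u_j$ is $\sigma$-integrable. Thus $\alpha\le d_{i+1}$ almost everywhere.

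3. Take a ball in which $T_p$ has positive mass, and let $L$ be a larger concentric closed ball. By the Chern--Levine--Nirenberg inequality, the mass of $(\ddc G_{i,n})^{p-q}\wedge T_q$ in the first ball is at most $C(\max_{L\cap\supp\,T_q}G_{i,n})^{p-q}$. We conclude by the first assertion.
\end{proof}

\section{Maps without Green current}

For $t=(a,\beta)\in(\C^*)^2$ with $a\ne1$, put
$$g_t(x,y):=\Big(y,\ \beta x\Big(\frac{y-a}{y-1}\Big)^2\Big),\qquad
f_t(x,y,w):=\big(g_t(x,y),\,xw^2\big).$$
The map $g_t$ is birational. We view $f_t$ as a rational map of $\P^3$. Let $\lambda:=1+\sqrt2$.

\begin{theorem}\label{div}
There are a smooth positive $(1,1)$-form $\Phi$ on $\P^3$ and a residual subset of the torus $|a|=|\beta|=1$ on which the following hold. The dynamical degrees of $f_t$ are $\lambda_1=\lambda$, $\lambda_2=2\lambda$ and $\lambda_3=2$, so that $2$ is a break. The means
$$\frac1N\sum_{n=1}^N\lambda_2^{-n}\langle(f_t^n)^*\omega^2,\Phi\rangle$$
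have lower limit $0$ and a positive upper limit. No sequence of multiples of the currents $(f_t^n)^*\omega^2$ converges to a nonzero current.
\end{theorem}

The mechanism is as follows. If the first $n$ steps of an orbit of $g_t$ include a very close passage to $x=0$, then $w$ must start very large in order to be of moderate size at time $n$. A very close passage to $x=\infty$ forces $w$ to start very small. We arrange that each kind of passage dominates in turn.

Put $\gamma:=\beta a^2$. We call $t$ {\it $0$-resonant} if $a\gamma^m=1$ for some $m\ge1$, and {\it $\infty$-resonant} if $\beta^m=a$ for some $m\ge1$. Otherwise $t$ is {\it non-resonant}.

Fix $n\ge2$ and two lines $L=\{y=ux+v\}$ and $L'=\{y=u'x+v'\}$. Their closures in $\P^1\times\P^1$ are curves of bidegree $(1,1)$. A {\it chain} is a point $(x_0,\ldots,x_{n+1})$ of $(\P^1)^{n+2}$ such that $(x_0,x_1)\in\overline L$, $(x_n,x_{n+1})\in\overline{L'}$, and
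\begin{equation}\label{chain}
x_{j+1}(x_j-1)^2=\beta x_{j-1}(x_j-a)^2\qquad(1\le j\le n).
\end{equation}
Each equation is understood in homogeneous form, with multidegree $(1,2,1)$. A chain is {\it proper} if all its entries are in $\C^*$. It is then an orbit of $g_t$. There is also the {\it trivial} chain $(\infty,\ldots,\infty)$.

Let $D_n(t)$ be the degree of $g_t^n$ on $\P^2$. For almost every pair $(L,L')$, there are exactly $D_n(t)$ proper chains, and they are simple solutions of the system.

\begin{lemma}\label{chains}
Fix $t$ and $n$. For almost every $(L,L')$, the trivial chain is a simple solution, and every other chain has $x_0,x_1,x_n,x_{n+1}\in\C^*$. Such a chain can have an entry $0$ only if $t$ is $0$-resonant, and an entry $\infty$ only if $t$ is $\infty$-resonant.
\end{lemma}

\begin{proof}
If $x_j\notin\{a,1\}$, equation (\ref{chain}) says that $x_{j+1}$ is a nonzero multiple of $x_{j-1}$. The factor is $\gamma$ when $x_j=0$ and $\beta$ when $x_j=\infty$. If $x_j=a$, the equation says that $x_{j-1}=\infty$ or $x_{j+1}=0$. If $x_j=1$, it says that $x_{j-1}=0$ or $x_{j+1}=\infty$.

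Consider a maximal run $x_i=x_{i+2}=\cdots=x_l=0$. The entries adjacent to these zeros form a geometric progression of ratio $\gamma$. Its first term is $v$ if $i=0$, is $-v/u$ if $i=1$, and is $a$ if $i\ge2$, by maximality. Its last term is $-v'/u'$ if $l=n+1$, is $v'$ if $l=n$, and is $1$ if $l\le n-1$. For almost all lines, the only possible pair of first and last terms is $(a,1)$. Then $2\le i\le l\le n-1$ and $t$ is $0$-resonant.

If one of $x_0,x_1,x_n,x_{n+1}$ is $\infty$, then two consecutive entries are $\infty$, and the chain is trivial. Otherwise, the entries adjacent to a maximal run of $\infty$ form a geometric progression of ratio $\beta$ from $1$ to $a$. So $t$ is $\infty$-resonant.

In the coordinates $\zeta_j=1/x_j$, the linearized system at the trivial chain is
$$\zeta_0=u\zeta_1,\qquad\zeta_{j-1}=\beta\zeta_{j+1},\qquad\zeta_n=u'\zeta_{n+1}.$$
For almost all $u,u'$ it has only the zero solution.
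\end{proof}

\begin{lemma}\label{degrees}
For non-resonant $t$, the degree $D_n(t)=:D_n$ is independent of $t$, and $D_n\sim c\lambda^n$ with $c>0$. For resonant $t$, we have $D_n(t)/D_n\to0$.
\end{lemma}

\begin{proof}
If $t$ is non-resonant, Lemma \ref{chains} shows that $D_n(t)+1$ is the intersection number of the $n+2$ divisors defining the chains. This number is the permanent of the tridiagonal matrix with diagonal $(1,2,\ldots,2,1)$ and with $1$ on the two adjacent diagonals. It equals $2P_n$, where $P_0=1$, $P_1=2$ and $P_{n+1}=2P_n+P_{n-1}$. The first assertion follows.

On $\P^1\times\P^1$, the indeterminacy points of $g_t$ are $(0,1)$ and $(\infty,a)$. The action of $g_t$ on $H^{1,1}$ has matrix $M=\left(\begin{smallmatrix}0&1\\1&2\end{smallmatrix}\right)$, with spectral radius $\lambda$. The contracted curves have the orbits
$$\{y=a\}\mapsto(a,0)\mapsto(0,a\gamma)\mapsto(a\gamma,0)\mapsto(0,a\gamma^2)\mapsto\cdots,$$
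$$\{y=1\}\mapsto(1,\infty)\mapsto(\infty,\beta)\mapsto(\beta,\infty)\mapsto(\infty,\beta^2)\mapsto\cdots.$$
If $t$ is resonant, one of them reaches an indeterminacy point. By the criterion for algebraic stability \cite{Si,DiF}, the matrix of $(g_t^m)^*$ then differs from $M^m$ for some $m\ge2$. It is entrywise at most $M^m$, and $M^m$ has positive entries. By the Perron--Frobenius theorem its spectral radius is less than $\lambda^m$. Submultiplicativity gives $\lambda_1(g_t)<\lambda$.
\end{proof}

Let $\pi:\P^3\dashrightarrow\P^2$ be the projection $(x,y,w)\mapsto(x,y)$. Its center $o$ does not lie on the plane $\{w=0\}$. Fix a smooth function $0\le\chi\le1$ on $\P^3$, equal to $1$ near this plane and to $0$ near $o$. The form $\Phi:=\chi\,\pi^*\omega_{\P^2}$ is smooth on $\P^3$. For non-resonant $t$, put
$$A_n(t):=\frac{\langle(f_t^n)^*\omega^2,\Phi\rangle}{2^nD_n}.$$

\begin{lemma}\label{limits}
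Fix $n\ge2$, and let $t$ tend to $t_0$ through non-resonant parameters.
\begin{enumerate}
\item If $t_0$ is non-resonant, then $A_n(t)\to A_n(t_0)$.
\item If $t_0$ is $0$-resonant only, then $\limsup A_n(t)\le D_n(t_0)/D_n$.
\item If $t_0$ is $\infty$-resonant only, then $\liminf A_n(t)\ge1-D_n(t_0)/D_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Almost every line of $\P^3$ has the form $\{(x,y)\in L',\ w=\ell(x)\}$ with $\ell$ affine. By Crofton's formula, $A_n(t)$ is an average over $(L,L',\ell)$, for a fixed absolutely continuous probability measure. The quantity averaged is the mean of $\chi$ over the $2^nD_n$ points $(x_0,x_1,w)$ such that $(x_j)$ is a proper chain and
\begin{equation}\label{fiber}
w^{2^n}\prod_{j=0}^{n-1}x_j^{2^{n-1-j}}=\ell(x_n).
\end{equation}
In particular $0\le A_n\le1$.

Take a sequence of parameters tending to $t_0$. Fix $(L,L')$ generic for all of them and for $t_0$. By Fatou's lemma, it suffices to prove the assertions for the average over $\ell$ alone. After passing to a subsequence, we may suppose that the $D_n$ proper chains converge. Their limits are chains for $t_0$.

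A simple chain for $t_0$ is approached by exactly one chain. The trivial chain exists for all parameters, so it is not the limit of a proper chain. Exactly $D_n(t_0)$ of our chains therefore have a proper limit. This proves the first assertion.

In the second case, each remaining limit has no entry $\infty$, and has a zero among $x_2,\ldots,x_{n-1}$. The product in (\ref{fiber}) tends to $0$. For almost every $\ell$, the right side has a nonzero limit. So $w\to\infty$ while $(x_0,x_1)$ stays bounded, and $(x_0,x_1,w)$ tends to $o$, where $\chi=0$.

In the third case, the product tends to $\infty$ for each remaining chain, while the right side stays bounded. So $w\to0$ and $\chi(x_0,x_1,w)\to1$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{div}]
We work in the torus $|a|=|\beta|=1$, with $a\neq1$. The $0$-resonant parameters form the curves $a^{2m+1}\beta^m=1$, and the $\infty$-resonant ones the curves $\beta^m=a$. Each of the two unions is dense, and two curves of different kinds meet in a finite set. So the parameters of case 2 of Lemma \ref{limits} are dense, and so are those of case 3. The non-resonant parameters form a dense $G_\delta$ set $\mathcal G$.

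Put $\bar A_N:=N^{-1}\sum_{n=2}^NA_n$. For $j\ge2$, consider
$$\bigcup_{N\ge j}\{t\in\mathcal G,\ \bar A_N(t)<1/j\}
\quad\mbox{and}\quad
\bigcup_{N\ge j}\{t\in\mathcal G,\ \bar A_N(t)>1-1/j\}.$$
These sets are open in $\mathcal G$. By Lemmas \ref{degrees} and \ref{limits}, the closure of the first contains all parameters of case 2, and the closure of the second all those of case 3. So they are dense. By Baire's theorem, $\liminf\bar A_N=0$ and $\limsup\bar A_N=1$ on a residual set.

For non-resonant $t$, the map $g_t$ has dynamical degrees $1,\lambda,1$, and $f_t$ has degree $2$ on the fibers of $\pi$. The product formula of \cite{DN} gives $\lambda_j(f_t)=\max(\lambda_j(g_t),2\lambda_{j-1}(g_t))$, which are the stated values. Since $2^nD_n\sim c\lambda_2^n$, the assertion on the means follows.

Finally, $\delta_2(n)\ge\lambda_2^n$ by submultiplicativity. The degree $\delta_2(n)$ of $f_t$ is at most its generic value in the family, which is $O(\lambda_2^n)$ by Theorem \ref{main}. So $\langle\omega_n^2,\Phi\rangle/\delta_2(n)$ has lower limit $0$ and a positive upper limit. If some multiples of $\omega_n^2$ had a nonzero limit, then $\omega_n^2/\delta_2(n)$ would converge, a contradiction.
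\end{proof}

\begin{corollary}\label{lift}
For every $k\ge4$ there is a polynomial map of $\C^k$ of degree $5$ for which $p=k-1$ is a break and $\lambda_p^{-n}\omega_n^p$ diverges on $\P^k$, even in the Ces\`aro sense. For all $2\le p\le k-1$, the same happens at the break $p$ for a rational map of a projective manifold of dimension $k$.
\end{corollary}

\begin{proof}
The map $f=f_t$ of Theorem \ref{div} has algebraic degree $5$. Let $\tilde f$ be its homogeneous lift to $\C^4$, and let $\Pi:\P^4\dashrightarrow\P^3$ be the projection from the origin. By \cite{DN}, the multipliers of $\tilde f$ are those of $f$ together with $5$. So $3$ is a break, and $\lambda_3(\tilde f)=5\lambda_2(f)$.

Unitary invariance gives $\Pi_*\omega_{\P^4}^3=\omega^2$. Since $\tilde f^n$ has degree $5^n$ on the fibers of $\Pi$,
$$\langle(\tilde f^n)^*\omega_{\P^4}^3,\Pi^*\Phi\rangle=5^n\langle(f^n)^*\omega^2,\Phi\rangle.$$
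The form $\Pi^*\Phi$ is integrable, and smooth outside the origin. Near the origin, $(\tilde f^n)^*\omega_{\P^4}^3$ tends to zero uniformly. So we may cut off $\Pi^*\Phi$ there, and the divergence persists for a smooth test form.

Repeating the lift gives the first assertion. For the second, take the product of the example on $\P^{p+1}$ with the identity of $\P^{k-p-1}$. This only adds multipliers equal to $1$. Multiply the test form by the volume form of the second factor.
\end{proof}

\section{Further remarks}

Both inequalities in the definition of a break are needed in Theorem \ref{main}. The map $(x,y)\mapsto(y^4,x)$ has $\alpha_1=\alpha_2=2$, and its normalized forms $\omega_n$ have different limits along even and odd $n$. A non-unitary linear involution of $\P^1$ has $\alpha_1=1>\alpha_2=0$, and its forms $\omega_n$ alternate between two values.

On $\P^k$, Russakovskii and Shiffman \cite{RS} proved that if $\lambda_{p-1}<\lambda_p$, then $\delta_p(n)^{-1}\big((f^n)^*[W]-\omega_n^p\big)\to0$ for all linear subspaces $W$ of codimension $p$ outside a pluripolar subset of the Grassmannian. So, in the setting of Theorem \ref{main}, the preimages of these subspaces equidistribute towards $T_p$. For the maps of Theorem \ref{div}, the preimages of quasi-every line have no limiting distribution.

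Let $f$ be a polynomial automorphism of $\C^k$ defined over $\Qbar$, with one dynamical degree $\lambda_p$ larger than the others. Then $p$ is a break for $f$ and $k-p$ is a break for $f^{-1}$. So $f$ has a forward and a backward Green current of complementary bidegrees. These are the currents obtained under regularity assumptions in \cite{Si,GS} and \cite[Remark 3.9]{DS1}.

Every complex rational map of $\P^k$ is a $\Qbar$-generic member of a family defined over $\Qbar$. The $\Qbar$-generic parameters are all conjugate under field automorphisms of $\C$, and their complement is pluripolar. Hence every such map has a Galois conjugate satisfying Theorem \ref{main}. By Theorem \ref{div}, convergence to a Green current is therefore not invariant under field automorphisms. In particular, it cannot be decided from the degree sequences or from algebraic stability.

Two questions remain open. We do not describe the exceptional parameters explicitly. Also, the divergence in Corollary \ref{lift} is on $\P^k$. We do not know whether, for a polynomial map, the restrictions to $\C^k$ can diverge at a break.

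\section{Appendix: arithmetic intersection numbers}

We refer to \cite{BGS,YZ} for the intersection theory of Hermitian line bundles. Our way of polarizing the base $B$ is that of Moriwaki \cite{Mo}.

Choose a number field $K\subset\C$, not contained in $\mathbb R$, over which the family and projective embeddings of $X$ and $B$ are defined. Any computation involves finitely many iterates. We make it on a smooth projective $K$-variety $\Gamma$, with a birational morphism to $B\times X$, on which these iterates are morphisms to $X$. We use line bundles with smooth Hermitian metrics on projective flat models of $\Gamma$ over the integers of $K$. They are written additively, and a {\it class} is a real linear combination of them. A bundle is {\it nef} if its curvature is semi-positive and its arithmetic degree on every integral curve of the model is non-negative. Positive rational combinations of nef bundles are also called nef.

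For a smooth real function $\varphi$ on $\Gamma(\C)$, let $[\varphi]$ be the trivial bundle with metric $e^{-\varphi}$ at the place given by $K\subset\C$, and with the trivial metric elsewhere. Its curvature is $\ddc\varphi$. Put $F:=[1]$. Let $H_B$ and $H'_n$ be the pull-backs of $\mathcal O(1)$, with its Fubini--Study metrics, by $t$ and by $f_t^n(x)$. Put $H_n:=H_n'+F$. All these bundles are nef. If $L$ is nef, $\varphi\ge0$ and $c_1(L)+\ddc\varphi\ge0$, then $L+[\varphi]$ is nef.

For a smooth $\omega_B$-psh function $0\le\psi\le2$, set
$$\h_\psi(L_0\cdots L_k):=c\,(H_B+[\psi])^b\cdot L_0\cdots L_k.$$
The constant $c>0$ is independent of $\psi$ and is chosen so that
\begin{equation}\label{vertical}
\h_\psi([\varphi]L_1\cdots L_k)=\int_B\Big(\int_{\Gamma_t}\varphi\,c_1(L_1)\wedge\cdots\wedge c_1(L_k)\Big)d\nu_\psi(t).
\end{equation}
We write $\h$ for the case $\psi\equiv2$. By (\ref{vertical}), a product containing $F^2$ vanishes, and $\delta_I=\h(FH_IH_0^{k-r})$ for a list $I$ of length $r$. We define
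$$\hat\delta_r(n):=\h(H_n^rH_0^{k+1-r})>0\qquad(0\le r\le k+1).$$

We use three standard facts. First, products of nef classes are non-negative, and they do not decrease when a class $[\varphi]$ with $\varphi\ge0$ is added to one factor. In particular $0\le\h_\psi\le\h$ on nef classes. Second, by the projection formula, raising all indices by $1$ in a product of classes $H_n$ and $F$ multiplies it by $\lambda_k$. Third, when $X=\P^k$, the equation of the hyperplane at infinity gives an integral section of $H_j'$ of norm at most $1$ at all infinite places. At our place its norm is $e^{-u_j}$. The induction formula for arithmetic intersection numbers then gives, for nef $L_i$,
\begin{equation}\label{height}
\int_B\Big(\int_{\Gamma_t}u_j\,c_1(L_1)\wedge\cdots\wedge c_1(L_k)\Big)d\nu_\psi(t)\le\h(H_jL_1\cdots L_k).
\end{equation}

The main input is the arithmetic Hodge index theorem \cite[Theorem 1.3]{YZ}. {\it Let $\Gamma$ be a normal, geometrically integral projective variety of dimension $n$ over a number field. Let $L_1,\ldots,L_{n-1}$ be nef Hermitian $\mathbb Q$-line bundles which are big on $\Gamma$. If a Hermitian $\mathbb Q$-line bundle $M$ has geometric intersection number $M\cdot L_1\cdots L_{n-1}=0$ on $\Gamma$, then the arithmetic intersection number $M^2\cdot L_1\cdots L_{n-1}$ is non-positive.} The condition on $M$ is rational, so the statement extends to real classes.

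\begin{proposition}\label{hodge}
Let $\Theta$ be a product of $k-1$ nef classes and $Q(x,y):=\h_\psi(xy\,\Theta)$. If $Q(e,e)\ge0$ and $Q(e,\cdot)\ne0$, then $Q$ is negative semi-definite on $e^\perp$.
\end{proposition}

\begin{proof}
Add $\epsilon(H_B+H_0)$, with $\epsilon>0$ rational, to each factor of $\Theta$ and to $H_B+[\psi]$. These classes become big on $\Gamma$. By the Hodge index theorem, the perturbed form is negative semi-definite on a hyperplane. So it is not positive definite on any plane. Letting $\epsilon\to0$, we see that the same is true of $Q$.

Suppose that $x\in e^\perp$ and $Q(x,x)>0$. Choose $y\in x^\perp$ with $Q(y,e)>0$. For large $\tau$, the form $Q$ is positive definite on the plane spanned by $x$ and $y+\tau e$. This is a contradiction.
\end{proof}

The next statement is a reverse Khovanskii--Teissier inequality. That such inequalities follow formally from the signature was observed by Hu and Xiao \cite{HX}.

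\begin{proposition}\label{rKT}
Let $a$ be a nef class. Let $P$, $P'$ and $\Xi$ be products of $r$, $r'$ and $k+1-r-r'$ nef classes. Then
$$\h(PP'\Xi)\,\h(a^{r+r'}\Xi)\le2^{rr'}\,\h(Pa^{r'}\Xi)\,\h(a^rP'\Xi).$$
\end{proposition}

\begin{proof}
Write $P=x_1\cdots x_r$ and $P'=y_1\cdots y_{r'}$, and put
$$N_{i,j}:=\h(x_1\cdots x_i\,y_1\cdots y_j\,a^{r+r'-i-j}\,\Xi).$$
We may suppose $N_{0,0}>0$. After adding small multiples of $a$ to the $x_i$ and $y_j$, all the $N_{i,j}$ are positive.

Let $Q$ be as in Proposition \ref{hodge} with $Q(a,a)>0$, and let $x,y$ be nef. The orthogonal projection of $x$ to $a^\perp$ has square between $-Q(a,x)^2/Q(a,a)$ and $0$, and likewise for $y$. The Cauchy--Schwarz inequality on $a^\perp$ then gives
$$Q(x,y)\,Q(a,a)\le2\,Q(a,x)\,Q(a,y).$$
Hence $N_{i,j}N_{i-1,j-1}\le2N_{i,j-1}N_{i-1,j}$. The product of these inequalities over $1\le i\le r$ and $1\le j\le r'$ is the one claimed.
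\end{proof}

The growth rate in part 3 below is due to Song \cite{So} for a single map. We include a proof which covers families.

\begin{proposition}\label{growth}
With constants $C$ depending only on the family, the following hold.
\begin{enumerate}
\item For every product $\Theta$ of $k$ nef classes,
$$C^{-1}\h(H_n\Theta)\le\h(H_{n+1}\Theta)\le C\,\h(H_n\Theta).$$
\item For $m\ge n$ and $0\le r\le l\le k+1$,
$$\h(H_m^rH_n^{l-r}H_0^{k+1-l})\le C\,\hat\delta_r(m-n)\,\hat\delta_l(n).$$
If moreover $l\le k$, then
$$C^{-1}\frac{\delta_r(m-n)\,\delta_l(m)}{\delta_l(m-n)}
\le\h(FH_m^rH_n^{l-r}H_0^{k-l})\le C\,\delta_r(m-n)\,\delta_l(n).$$
\item For $1\le r\le k+1$, we have $\limsup\hat\delta_r(n)^{1/n}\le\max(\lambda_{r-1},\lambda_r)$. If $\lambda_{r-1}<\lambda_r$ and $\delta_r(n)=O(\lambda_r^n)$, then $\hat\delta_r(n)=O(\lambda_r^n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each estimate combines Proposition \ref{rKT} with the projection formula. The powers of $\lambda_k$ coming from the latter cancel.

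1. Take $\Xi=1$, $P'=\Theta$, and $(a,P)=(H_n,H_{n+1})$ or $(H_{n+1},H_n)$.

2. Take $a=H_n$. For the two upper bounds, take $P=H_m^r$ and $\Xi=1$ or $\Xi=F$, with the remaining factors in $P'$. For the lower bound, take $\Xi=FH_m^r$, $P=H_m^{l-r}$ and $P'=H_0^{k-l}$.

3. We have $\hat\delta_{k+1}(n)=\lambda_k^n\hat\delta_{k+1}(0)$. For $r\le k$, take $\Xi=1$, $P=H_{n+m}^r$, $P'=H_0^{k+1-r}$ and $a=H_n+[\tau]$, where $\tau:=\hat\delta_r(n)/\delta_{r-1}(n)$. Then
$$\h(a^{k+1})\ge\tau\lambda_k^n,\qquad\h(a^rP')=(r+1)\hat\delta_r(n),$$
$$\h(Pa^{k+1-r})\le\lambda_k^n\big(\hat\delta_r(m)+k\tau\delta_r(m)\big).$$
Therefore, with $C_k$ depending only on $k$,
$$\hat\delta_r(m+n)\le C_k\,\delta_{r-1}(n)\,\hat\delta_r(m)+C_k\,\hat\delta_r(n)\,\delta_r(m).$$
Fix $n$ and iterate this inequality in $m$. The growth rate of $\hat\delta_r$ is at most the larger of $(C_k\delta_{r-1}(n))^{1/n}$ and $\lambda_r$. Letting $n\to\infty$ gives the first assertion. For the second, fix $n$ such that $C_k\delta_{r-1}(n)<\lambda_r^n$. The same iteration then bounds $\lambda_r^{-m}\hat\delta_r(m)$ by a convergent geometric series.
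\end{proof}

\small
\begin{thebibliography}{DTV}
\bibitem[BT]{BT} E. Bedford and B. A. Taylor, A new capacity for plurisubharmonic functions, {\it Acta Math.} 149 (1982).
\bibitem[BGS]{BGS} J.-B. Bost, H. Gillet and C. Soul\'e, Heights of projective varieties and positive Green forms, {\it J. Amer. Math. Soc.} 7 (1994).
\bibitem[Bu]{Bu} X. Buff, Courants dynamiques pluripolaires, {\it Ann. Fac. Sci. Toulouse Math.} 20 (2011).
\bibitem[DaF]{DaF} N.-B. Dang and C. Favre, Spectral interpretations of dynamical degrees and applications, {\it Ann. of Math.} 194 (2021).
\bibitem[DTV]{DTV} H. De Th\'elin and G. Vigny, Entropy of meromorphic maps and dynamics of birational maps, {\it M\'em. Soc. Math. Fr.} 122 (2010).
\bibitem[DiF]{DiF} J. Diller and C. Favre, Dynamics of bimeromorphic maps of surfaces, {\it Amer. J. Math.} 123 (2001).
\bibitem[DR]{DR} J. Diller and R. Roeder, Equidistribution without stability for toric surface maps, preprint (2023).
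\bibitem[DDS]{DDS} T.-C. Dinh, R. Dujardin and N. Sibony, On the dynamics near infinity of some polynomial mappings in $\C^2$, {\it Math. Ann.} 333 (2005).
\bibitem[DN]{DN} T.-C. Dinh and V.-A. Nguy\^en, Comparison of dynamical degrees for semi-conjugate meromorphic maps, {\it Comment. Math. Helv.} 86 (2011).
\bibitem[DS1]{DS1} T.-C. Dinh and N. Sibony, Dynamique des applications polynomiales semi-r\'eguli\`eres, {\it Ark. Mat.} 42 (2004). Numbering follows the arXiv version.
\bibitem[DS2]{DS2} T.-C. Dinh and N. Sibony, Une borne sup\'erieure pour l'entropie topologique d'une application rationnelle, {\it Ann. of Math.} 161 (2005).
\bibitem[DS3]{DS3} T.-C. Dinh and N. Sibony, Super-potentials of positive closed currents, intersection theory and dynamics, {\it Acta Math.} 203 (2009).
\bibitem[Fa]{Fa} C. Favre, Points p\'eriodiques d'applications birationnelles de $\P^2$, {\it Ann. Inst. Fourier} 48 (1998).
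\bibitem[FJ]{FJ} C. Favre and M. Jonsson, Dynamical compactifications of $\C^2$, {\it Ann. of Math.} 173 (2011).
\bibitem[Gu]{Gu} V. Guedj, Ergodic properties of rational mappings with large topological degree, {\it Ann. of Math.} 161 (2005).
\bibitem[GS]{GS} V. Guedj and N. Sibony, Dynamics of polynomial automorphisms of $\C^k$, {\it Ark. Mat.} 40 (2002).
\bibitem[GZ]{GZ} V. Guedj and A. Zeriahi, Intrinsic capacities on compact K\"ahler manifolds, {\it J. Geom. Anal.} 15 (2005).
\bibitem[Hu]{Hu} F. Hu, Degree growth of rational and meromorphic self-maps, arXiv:2610.18094.
\bibitem[HS]{HS} F. Hu and J. Song, Height growth of rational self-maps, arXiv:2610.33570.
\bibitem[HX]{HX} J. Hu and J. Xiao, Intersection theoretic inequalities via Lorentzian polynomials, {\it Math. Ann.} 390 (2024).
\bibitem[JR]{JR} M. Jonsson and P. Reschke, On the complex dynamics of birational surface maps defined over number fields, {\it J. Reine Angew. Math.} 744 (2018).
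\bibitem[Mo]{Mo} A. Moriwaki, Arithmetic height functions over finitely generated fields, {\it Invent. Math.} 140 (2000).
\bibitem[RS]{RS} A. Russakovskii and B. Shiffman, Value distribution for sequences of rational mappings and complex dynamics, {\it Indiana Univ. Math. J.} 46 (1997).
\bibitem[Si]{Si} N. Sibony, Dynamique des applications rationnelles de $\P^k$, {\it Panor. Synth\`eses} 8 (1999).
\bibitem[So]{So} J. Song, A high-codimensional Yuan's inequality and its application to higher arithmetic degrees, preprint (2023).
\bibitem[Xi]{Xi} J. Xie, Algebraic dynamics and recursive inequalities, arXiv:2402.12678.
\bibitem[YZ]{YZ} X. Yuan and S.-W. Zhang, The arithmetic Hodge index theorem for adelic line bundles, {\it Math. Ann.} 367 (2017).
\end{thebibliography}
\end{document}
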